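\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
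\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ban}{Ban}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Locally analytic $\Ext$ groups and non-trianguline blocks for $\GL_2(\Q_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that taking locally analytic vectors preserves all $\Ext$ groups between admissible unitary Banach representations of $\GL_2(\Q_p)$ of finite length. We deduce a categorical form of the locally analytic $p$-adic Langlands correspondence for all non-trianguline blocks.
\end{abstract}

\section{Introduction}\label{intro}
Fix a prime $p$ and a finite extension $E/\Q_p$, and put $G=\GL_2(\Q_p)$. Colmez \cite{Col10,Col16} attaches an admissible locally analytic representation $\pi(D)$ of $G$ to a $(\varphi,\Gamma)$-module $D$ of rank two over the Robba ring $\cR_E$. If $D=D_{\rig}(\rho)$ for an absolutely irreducible Galois representation $\rho$, then $\pi(D)=\Pi(\rho)^{\an}$ for a unitary Banach representation $\Pi(\rho)$. Extensions between representations of $G$ should reflect the way their parameters vary in moduli. For Banach representations this is a theorem of Pa\v{s}k\=unas \cite{Pas,PT}, and Dotto, Emerton and Gee \cite{DEG} have constructed a categorical correspondence for smooth $p$-power torsion representations. A locally analytic counterpart is conjectured in \cite[\S6.2]{EGH}.

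The de Rham case shows what is new in the locally analytic setting. Let $\Delta$ be a de Rham $(\varphi,\Gamma)$-module of rank two and weights $(0,0)$, whose Weil--Deligne representation is absolutely irreducible, and let $k\geq1$. The submodules $D_x\subset\Delta$ of weights $(0,k)$ are parametrized by their Hodge filtrations, that is, by the lines $\cL_x\subset D_{\dR}(\Delta)$. These lines form a projective line $C$. By \cite{Col19} there are non-split exact sequences
\begin{equation}\label{seqD}
0\to\pi_{\alg}\to\pi(D_x)\to\pi_c\to0,
\end{equation}
where $\pi_{\alg}$ and $\pi_c$ are irreducible and do not depend on $x$. Here $\pi_{\alg}=\pi_\infty\otimes\Sym^{k-1}E^2$ with $\pi_\infty$ smooth and supercuspidal. Breuil \cite{Br} conjectured, and Ding \cite[Thm.~2.5]{Din1} proved, that there is an isomorphism
\begin{equation}\label{breuil}
\Ext^1_G(\pi_c,\pi_{\alg})\cong D_{\dR}(\Delta)
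\end{equation}
which takes the line spanned by the class of \eqref{seqD} to $\cL_x$. This determines one $\Ext$ group, and leads to the following question.

\begin{question}\label{ques}
(1) Do $\Pi(\rho)$ and $\Pi(\rho)^{\an}$ have the same $\Ext$ groups? In particular, does every locally analytic deformation of $\Pi(\rho)^{\an}$ come from a deformation of $\rho$?

(2) What is the category generated by $\pi_{\alg}$ and $\pi_c$ under extensions? Is \eqref{breuil} part of an equivalence with coherent sheaves on a moduli space of $(\varphi,\Gamma)$-modules?
\end{question}

We answer both parts, for every $p$. The answer to (1) is yes, for all admissible unitary representations of finite length (Theorem \ref{thmA}). For (2), the $(\varphi,\Gamma)$-modules of fixed determinant infinitesimally near the $D_x$ form a threefold $Y\supset C$. We show that the derived category in question is that of coherent sheaves on $Y$ supported on $C$ (Theorem \ref{thmC}), with
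\[
\pi_{\alg}\longleftrightarrow\cO_C(-1),\qquad \pi_c\longleftrightarrow\cO_C(-2)[1],\qquad \pi(D_x)\longleftrightarrow\text{the skyscraper sheaf at }x.
\]
The isomorphism \eqref{breuil} becomes $H^0(C,\cO(1))=D_{\dR}(\Delta)$. Altogether we determine the category of finite length representations whose constituents come from non-trianguline $(\varphi,\Gamma)$-modules, and all its $\Ext$ groups (Theorem \ref{thmD}).

\begin{remark}
(1) In degree $0$, Theorem \ref{thmA} is due to Colmez and Dospinescu \cite[Thm.~0.2]{CD}, and we use their description of $\Pi^{\an}$. In some trianguline cases, first order deformations of $\pi(D)$ have been compared with those of $D$ by computing with principal series; see \cite{BD1}. For higher $\Ext$ groups on the Banach side see also \cite{BaD}. Su \cite{Su} extended \eqref{breuil} to $\GL_2$ over finite extensions of $\Q_p$, and obtained the $\Ext^1$ in the opposite direction. Li, Su and Wu \cite{LSW} study the Bernstein--Zelevinsky duals of these representations. To our knowledge, neither $\Ext^1_G(\pi_c,\pi_c)$ nor $\Ext^1_G(\pi(D),\pi(D))$ for non-trianguline $D$ had been determined.

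(2) The proof of Theorem \ref{thmA} reduces $G$-cohomology to a Frobenius equation with coefficients in an Iwasawa algebra. We solve it by adapting the argument of Kedlaya \cite[\S1.2]{Ked} that $\varphi-1$ is bijective on $D_{\rig}/D^\dagger$. Theorem \ref{thmC} is then obtained by translation from the weights $(0,0)$. The translations of $\pi(D)$ were computed by Ding \cite{Din2}, and their use for $\Ext^1$ is due to Su \cite{Su}. Their relation with the Grothendieck--Springer resolution was found by Wu \cite{Wu}, whose results suggest the dictionary above.

(3) We do not describe the blocks which contain principal series, and we make no claim about extensions with irreducible representations outside the category of Theorem \ref{thmD}. Theorems \ref{thmA} and \ref{thmB} do include the unitary trianguline case.
\end{remark}

\section{Main results}\label{main}
We first fix notation. Let $Z$ be the centre of $G$, $K=\GL_2(\Z_p)$, and $I\subset K$ the upper Iwahori subgroup. Unless stated otherwise, Banach and locally analytic representations are admissible and have a fixed central character $\zeta$, which the context determines. For an open subgroup $H\supset Z$, let $\cD_H$ be the quotient of the distribution algebra $D(H,E)$ by the relations $z=\zeta(z)^{-1}$, $z\in Z$. For locally analytic $\pi,\pi'$, with continuous duals $\pi^\vee,\pi'^\vee$, put
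\[
\Ext^i_G(\pi',\pi):=\Ext^i_{\cD_G}(\pi^\vee,\pi'^\vee),
\]
computed in the category of all $\cD_G$-modules. For $i=1$ this classifies admissible extensions with central character $\zeta$. The condition on the centre is automatic if $\Hom_G(\pi',\pi)=0$, as in \eqref{breuil}.

Suppose $\zeta$ is unitary. Let $\Lambda_H$ be the quotient of $\cO_E[H]\otimes_{\cO_E[H\cap K]}\cO_E[[H\cap K]]$ by the same relations. It is noetherian if $H/Z$ is compact. Let $\Ban_\zeta$ be the abelian category of unitary Banach representations, and $\Ban^{\fl}_\zeta$ the subcategory of objects of finite length. By \cite[Thms.~5.2, 7.1]{ST03}, $\cD_G$ is flat over $\Lambda_G$, and for $\Pi\in\Ban_\zeta$ we have
\begin{equation}\label{ST}
\Pi^\vee\subset(\Pi^{\an})^\vee=\cD_G\otimes_{\Lambda_G}\Pi^\vee .
\end{equation}

\begin{theorem}\label{thmA}
Let $\Pi,\Pi'\in\Ban_\zeta$, with $\Pi'$ of finite length. For all $i\geq0$, base change gives an isomorphism
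\[
\Ext^i_{\Lambda_G[1/p]}(\Pi^\vee,\Pi'^\vee)\xrightarrow{\ \sim\ }\Ext^i_G(\Pi'^{\an},\Pi^{\an}).
\]
If $\Pi$ also has finite length, the source is the Yoneda group $\Ext^i(\Pi',\Pi)$ of $\Ban^{\fl}_\zeta$.
\end{theorem}

So $\Pi\mapsto(\Pi^{\an})^\vee$ embeds $D^b(\Ban^{\fl}_\zeta)^{\mathrm{op}}$ fully faithfully in the derived category of $\cD_G$-modules. In particular the class of the $\Pi^{\an}$, for $\Pi\in\Ban_\zeta^{\fl}$, is closed under extensions.

We normalize $\pi(D)$ as in \cite{Din1}. Its central character $\omega_D$ corresponds to $\wedge^2D\otimes\varepsilon^{-1}$, where the cyclotomic character $\varepsilon$ has weight $1$. Consider the condition
\begin{equation}\tag{$*$}
\text{a twist of $D$ is $D_{\rig}(\rho)$ with $\rho$ absolutely irreducible of dimension two.}
\end{equation}
``Non-trianguline'' will mean non-trianguline over every finite extension of $E$. By the slope filtration theorem, such a $D$ satisfies $(*)$ once $E$ is large enough, and we assume this for the modules we consider.

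Under $(*)$, let $R_D$ be the universal deformation ring of $D$ with fixed determinant. Since $H^0(\ad^0\rho)=H^2(\ad^0\rho)=0$, it is a power series ring over $E$ in three variables. For an $R_D$-module $M$ of finite length, let $D_M$ be the tensor product of $M$ with the universal deformation. Let $\pi(D_M)$ be the representation attached to $D_M$ by the Banach correspondence, by taking locally analytic vectors and undoing the twist. Let $\cC(D)$ be the category of successive extensions of copies of $\pi(D)$.

\begin{theorem}\label{thmB}
Suppose that $D$ satisfies $(*)$.

(1) The functor $M\mapsto\pi(D_M)$ is an equivalence from $R_D$-modules of finite length to $\cC(D)$, and $\Ext^i_{R_D}(M',M)\cong\Ext^i_G(\pi(D_{M'}),\pi(D_M))$ for all $i$. In particular
\[
\Ext^\bullet_G(\pi(D),\pi(D))\cong\wedge^\bullet H^1(\ad^0D).
\]

(2) If $D'\not\cong D$ satisfies $(*)$ and $\omega_{D'}=\omega_D$, then $\Ext^i_G(\pi(D'),\pi(D))=0$ for all $i$.
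\end{theorem}

Now let $\Delta$ and $k$ be as in \S\ref{intro}. Put $R=R_\Delta$, with maximal ideal $\fm$. Below, $B$ denotes a local Artinian $E$-algebra with residue field $E$. Given $R\to B$, the Sen operator of $\Delta_B$ is nilpotent. So the vectors of $D^+_{\mathrm{dif}}(\Delta_B)$ on which $\Gamma$ acts unipotently form a free $B$-module $N_B$ of rank two, which generates $D^+_{\mathrm{dif}}(\Delta_B)$. The derivative $\nabla$ of the $\Gamma$-action acts on $N_B$ as the Sen operator. In the limit we get a free $R$-module $N$ of rank two, with $N/\fm N=D_{\dR}(\Delta)$, and an endomorphism $\nu=2\nabla$ of trace zero. Then $c:=\nu^2$ lies in $R$. Put
\[
S=R[h]/(h^2-c),\qquad A=\End_S(N\oplus S),
\]
where $h$ acts on $N$ by $\nu$.

Let $Y\subset\bP^1_R$ be the scheme of $\nu$-stable lines $\cL\subset N$, with $\cO(1)=N/\cL$. Its fibre over $\fm$ is $C$. A point $y=(R\to B,\cL)$ of $Y(B)$ gives a $\Gamma$-stable lattice in $D^+_{\mathrm{dif}}(\Delta_B)$, generated by $\cL$ and $t^kN_B$. By Berger's construction \cite{Ber}, this lattice defines a $(\varphi,\Gamma)$-module $t^k\Delta_B\subset D_y\subset\Delta_B$. If $x\in C(E)$ is the reduction of $y$, then $D_y$ is a deformation of $D_x$ with fixed determinant. In this way the completion of $Y$ along $C$ is the moduli space of all such deformations; see \cite{Wu}.

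By Lemma \ref{coord}, the entries of $\nu$ are coordinates on $R$. So $Y\to\Spec R$ is the Grothendieck--Springer map of $\fsl_2$ over the completion at $0$, and $Y$ is a small resolution of the ordinary double point $\Spec S$. The ring $A$ is the conifold algebra. This is the completed path algebra of the quiver with two vertices, arrows $a_1,a_2$ in one direction and $b_1,b_2$ in the other, modulo $a_1b_ia_2=a_2b_ia_1$ and $b_1a_ib_2=b_2a_ib_1$.

Let $\cC(\Delta,k)$ be the category of representations of finite length whose constituents are $\pi_{\alg}$ or $\pi_c$. Let $D^b_C(Y)$ be the bounded derived category of coherent sheaves on $Y$ with cohomology supported on $C$. Let $T_-$ be the translation to the infinitesimal character of $\pi(\Delta)$, which is recalled in \S\ref{proofs}.

\begin{theorem}\label{thmC}
(1) The category $\cC(\Delta,k)$ is equivalent to the category of $A$-modules of finite length. Its Yoneda $\Ext$ groups are the groups $\Ext^i_G$.

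(2) There is an equivalence $\fA:D^b(\cC(\Delta,k))\xrightarrow{\sim}D^b_C(Y)$ such that
\[
\fA(\pi_{\alg})=\cO_C(-1),\qquad\fA(\pi_c)=\cO_C(-2)[1],\qquad\fA(\pi(D_y))=y_*\cO_{\Spec B}
\]
for all $B$ and all $y\in Y(B)$. For $\pi\in\cC(\Delta,k)$ we have $T_-\pi\cong\pi(\Delta_M)$, where $M=R\Gamma(Y,\fA(\pi))$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\pi,\pi'\in\cC(\Delta,k)$. Then $\Ext^i_G(\pi',\pi)$ is finite dimensional and dual to $\Ext^{3-i}_G(\pi,\pi')$. If $\pi$ and $\pi'$ are irreducible, the dimensions for $i=0,1,2,3$ are
\[
1,0,0,1\quad\text{if }\pi\cong\pi',\qquad\qquad 0,2,2,0\quad\text{if }\pi\not\cong\pi'.
\]
The functor $\fA$ induces an isomorphism as in \eqref{breuil}.
\end{corollary}

In particular $\pi_c$ is rigid. For $k=1$, it is dual to an isotypic part of the functions on the Drinfeld tower, by \cite{DLB}.

By \cite{Col19}, if $D$ is non-trianguline then $\pi(D)$ is irreducible, unless $D$ is a twist of some $D_x$. By a \emph{non-trianguline block} we mean either a twist of some $\cC(\Delta,k)$, or a category $\cC(D)$ with $D$ non-trianguline and $\pi(D)$ irreducible.

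\begin{theorem}\label{thmD}
All the groups $\Ext^i_G$ between two distinct non-trianguline blocks vanish. Hence the category of finite length representations whose constituents occur in the $\pi(D)$, with $D$ non-trianguline, is the direct sum of these blocks.
\end{theorem}

\section{Proofs}\label{proofs}
Let $\Pi'\in\Ban^{\fl}_\zeta$ and $Q=(\Pi'^{\an})^\vee/\Pi'^\vee$. By \eqref{ST}, the $\Lambda_G$-module $Q$ is an exact functor of $\Pi'$. It vanishes if $\Pi'$ has finite dimension. By \cite{CDP}, $\Pi'$ is residually of finite length, so \cite[\S\S0.4--0.5, Ch.~VI]{CD} applies. After changing $\Pi'$ by finite dimensional representations, which does not change $Q$, we obtain an overconvergent \'etale $(\varphi,\Gamma)$-module $D^\dagger$, with extension $D_{\rig}$ to $\cR_E$, which has the following properties.
\begin{itemize}
\item[(a)] There are $G$-equivariant sheaves $U\mapsto D^\dagger\boxtimes U\subset D_{\rig}\boxtimes U$ on $\bP^1=\bP^1(\Q_p)$. Their sections over $\Z_p$ are $D^\dagger$ and $D_{\rig}$, on which $\mat{p^n}{i}{0}{1}$ acts by $(1+X)^i\varphi^n$.
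\item[(b)] There are compatible exact sequences of topological $G$-modules, with the same last term,
\[
0\to\Pi'^\vee\to D^\dagger\boxtimes\bP^1\to\pi''\to0,\qquad 0\to(\Pi'^{\an})^\vee\to D_{\rig}\boxtimes\bP^1\to\pi''\to0.
\]
\item[(c)] The stabilizer $ZI$ of $\Z_p$ preserves an \'etale lattice $D_0^\dagger\subset D^\dagger$. For arbitrarily small $r>0$, it acts continuously on the Fr\'echet space $D^{]0,r]}\subset D_{\rig}$ of elements which converge for $0<v_p(X)\leq r$.
\end{itemize}

Using a basis of $D_0^\dagger$, we write an element $x$ of $D_{\rig}^m$ as a vector of Laurent series. Put $v_s(x)=\inf(v_p(a)+js)$, where $aX^j$ runs through the terms of these series. Call $x$ \emph{integral} if all the $a$ lie in $\cO_E$, that is, if $x\in(D_0^\dagger)^m$. Integrality is a closed condition.

Put $\Lambda=\Lambda_{ZI}$. A continuous action of a compact group on a Fr\'echet space is equicontinuous. So by (c) and integration, $\Lambda$ acts equicontinuously on $D^{]0,r]}$ and preserves integral elements. The element $\mat01p0$ normalizes $I$ and exchanges $\Z_p$ with its complement. Hence the middle terms in (b) are $\Lambda_G$-modules, and the inclusions are $\Lambda_G$-linear by continuity. We obtain
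\[
Q=Q(\bP^1),\qquad\text{where }Q(U):=(D_{\rig}\boxtimes U)/(D^\dagger\boxtimes U).
\]
Write $F=Q(\Z_p)=D_{\rig}/D^\dagger$ and $g_i=\mat pi01$. Since $Ig_0I=\bigsqcup_{i=0}^{p-1}g_iI$, the sum $\cB=\bigoplus_{i=0}^{p-1}g_i\Lambda$ is a $\Lambda$-subbimodule of $\Lambda_G$. It acts on $D_{\rig}$ and preserves integral elements. The following lemma is the main step.

\begin{lemma}\label{key}
For every matrix $\theta\in M_m(\cB)$, the operator $1-\theta$ is bijective on $F^m$.
\end{lemma}
\begin{proof}
Take $r\leq1$ as in (c), so small that the matrix $P$ of $\varphi$ converges for $0<v_p(X)\leq r$. As $P$ is integral, $v_s(P)\geq(s/r)v_r(P)$ for $s\leq r$. Also $v_{s/p}(\varphi(f))=v_s(f)$ for a Laurent series $f$. So there is $c_0\geq0$ such that $v_{s/p}(\varphi x)\geq v_s(x)-c_0s$ for all $s\leq r$. Summing a geometric series gives $v_{r/p^n}(\varphi^nx)\geq v_r(x)-2c_0r$.

Since $\cB$ is a bimodule, $\theta^n=\sum_{i=0}^{p^n-1}(1+X)^i\varphi^n\circ\lambda_i$ with $\lambda_i\in M_m(\Lambda)$. By equicontinuity, there are therefore $s\in(0,r]$ and $c_1$ such that, with $w=\min(v_s,v_r)$,
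\begin{equation}\label{est}
v_{r/p^n}(\theta^nx)\geq w(x)-c_1\qquad\text{for all }n\geq0\text{ and }x\in(D^{]0,r]})^m.
\end{equation}
In each half of the proof we choose $r$ so that the given element lies in $(D^{]0,r]})^m$.

For injectivity, suppose $x-\theta x\in(D^\dagger)^m$. After scaling it is integral, and then $x-\theta^nx$ is integral for all $n$. Let $aX^j$ be a term of $x$ with $v_p(a)<0$. The corresponding coefficient of $\theta^nx$ has the same valuation, so $v_p(a)+jr/p^n\geq w(x)-c_1$. Letting $n\to\infty$, we see that the coefficients of $x$ are bounded. Thus $x\in(D^\dagger)^m$.

For surjectivity, let $y\in(D^{]0,r]})^m$. For any $j_0$, the terms of $y$ of degree less than $j_0$ form an element of $(D^\dagger)^m$. Removing them for large $j_0$, we may assume $w(y)\geq c_1+1$. Let $y_n$ be the sum of the terms $aX^j$ of $\theta^ny$ with $v_p(a)<0$. By \eqref{est}, each such term has $v_p(a)+jr/p^n\geq1$. Hence $j>0$, and for $s'\geq r/p^n$,
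\[
v_p(a)+js'\ \geq\ \frac{s'p^n}{r}\Big(v_p(a)+\frac{jr}{p^n}\Big)\ \geq\ \frac{s'p^n}{r}.
\]
So $y_n$ converges on the open unit disc, and $v_{s'}(y_n)\to\infty$ for each $s'>0$. Therefore $x=\sum_ny_n$ converges in $(D^{]0,r]})^m$, and
\[
x-\theta x-y=(y_0-y)+\sum_{n\geq0}(y_{n+1}-\theta y_n).
\]
Every summand on the right is integral, because $y_n-\theta^ny$ is integral. So $(1-\theta)x=y$ in $F^m$.
\end{proof}

A \emph{ball} is a $G$-translate of $\Z_p$ in $\bP^1$. Each ball $U$ is the disjoint union of its $p$ maximal proper sub-balls $U'$. Identify $\prod_UQ(U)$ with the coinduced module $\Coind_{ZI}^GF=\Hom_\Lambda(\Lambda_G,F)$, and put $(\Phi x)_U=\sum_{U'}x_{U'}$. The operator $\Phi$ is $\Lambda_G$-linear, since it is adjoint to the $\Lambda$-linear map $x\mapsto\sum_ix_{i+p\Z_p}$.

\begin{lemma}\label{tree}
The following sequence, whose first map is restriction, is exact:
\[
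0\to Q\to\prod_UQ(U)\xrightarrow{1-\Phi}\prod_UQ(U)\to0.
\]
\end{lemma}
\begin{proof}
Balls correspond to oriented edges of the Bruhat--Tits tree. The edges leaving a vertex $v$ give a partition $\bP^1=U_0\sqcup\dots\sqcup U_p$. The equation $(1-\Phi)x=y$ is the collection, over all $v$, of the equations
\begin{equation}\label{vertex}
x_{\bP^1\setminus U_i}=\sum_{j\neq i}x_{U_j}+y_{\bP^1\setminus U_i}\qquad(0\leq i\leq p).
\end{equation}
Fix $y$ and a vertex $v_0$. Prescribe $(x_{U_j})\in\bigoplus_jQ(U_j)=Q$ at $v_0$. Then \eqref{vertex} determines the $x_{\bP^1\setminus U_i}$ at $v_0$. We continue by induction on the distance from $v_0$. At $v\neq v_0$, let $U_0$ point towards $v_0$, so that $x_{U_0}$ and $x_{\bP^1\setminus U_0}$ are known. The equation for $i=0$ has a unique solution $(x_{U_1},\dots,x_{U_p})$, because $Q(\bP^1\setminus U_0)=\bigoplus_{j\geq1}Q(U_j)$. The other equations determine $x_{\bP^1\setminus U_i}$ for $i\geq1$. So there is exactly one solution for each prescribed element of $Q$. This proves the lemma.
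\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(1) Let $L\subset\Pi^\vee$ be the unit ball for an invariant norm. It is a $\Lambda_G$-module which is finitely generated over $\Lambda$. By \eqref{ST} and flatness, $\Ext^i_G(\Pi'^{\an},\Pi^{\an})=\Ext^i_{\Lambda_G}(L,(\Pi'^{\an})^\vee)$. So the first assertion says that $\Ext^\bullet_{\Lambda_G}(L,Q)=0$. By Lemma \ref{tree} and Shapiro's lemma, it suffices to show that $1-\Phi$ is bijective on $\Ext^\bullet_\Lambda(L,F)$.

In degree $0$ we have $(\Phi f)(l)=\sum_ig_if(g_i^{-1}l)$. Thus $\Phi f=\alpha\circ(1\otimes f)\circ\delta$, for the $\Lambda$-linear maps
\[
\delta:L\to\cB\otimes_\Lambda L,\quad l\mapsto\sum_ig_i\otimes g_i^{-1}l,\qquad\qquad\alpha:\cB\otimes_\Lambda F\to F,\quad b\otimes x\mapsto bx.
\]
The functor $\cB\otimes_\Lambda-$ is exact. So the same formula defines an endomorphism of the $\delta$-functor $\Ext^\bullet_\Lambda(-,F)$ on all $\Lambda_G$-modules. This $\delta$-functor is universal, since $\Lambda_G$ is free over $\Lambda$. Hence the formula gives $\Phi$ in every degree.

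Choose a resolution $L_\bullet\to L$ with $L_j=\Lambda^{m_j}$, and lift $\delta$ to $\delta_\bullet:L_\bullet\to\cB\otimes_\Lambda L_\bullet$. Then $\Phi$ is induced by the endomorphism $f\mapsto\alpha\circ(1\otimes f)\circ\delta_j$ of the complex $\Hom_\Lambda(L_\bullet,F)$. On the term $F^{m_j}$ it is given by a matrix over $\cB$. By Lemma \ref{key}, $1-\Phi$ is induced by an isomorphism of complexes. This proves the first assertion.

(2) The second assertion follows from Pa\v{s}k\=unas's theory. Let $\mathfrak P$ be the category Pontryagin dual to all smooth $\cO_E$-torsion representations with central character $\zeta$. Let $\mathfrak C\subset\mathfrak P$ be dual to those which are locally of finite length. The unit balls $L\subset\Pi^\vee$ and $L'\subset\Pi'^\vee$ lie in $\mathfrak C$.

By \cite[Thm.~1.1]{PT}, each block of $\mathfrak C$ is the category of pseudocompact modules over a ring $\mathcal E$ which is finite over its noetherian centre. The corresponding factor of $(\Ban_\zeta^{\fl})^{\mathrm{op}}$ is the category of finite dimensional $\mathcal E[1/p]$-modules. By the Artin--Rees lemma, Yoneda groups in this category agree with $\Ext_{\mathcal E[1/p]}$. Hence $\Ext^i(\Pi',\Pi)=\Ext^i_{\mathfrak C}(L,L')[1/p]$.

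Next, $\Ext_{\mathfrak C}=\Ext_{\mathfrak P}$, since an injective locally finite representation $J$ is injective among smooth ones \cite[Prop.~5.16]{Pas}. We recall why this holds for all $p$. By \cite{EP}, $J$ is injective for $ZK$. If $J\subsetneq J'$ were an essential extension, an irreducible $ZK$-subrepresentation $\sigma$ of $J'/J$ would lift to $J'$. It would generate a quotient of the compact induction $\ind_{ZK}^G\sigma$. By results of Barthel--Livn\'e and Breuil, this quotient either has finite length, and then lies in $J$, or equals $\ind_{ZK}^G\sigma$, and then meets $J$ trivially. Both are impossible.

Finally, let $\tilde I$ be the normalizer of $I$. The tree gives an exact sequence
\begin{equation}\label{MV}
0\to L'\to\Coind_{ZK}^GL'\to\Coind_{\tilde I}^G(L'\otimes\mathrm{sgn})\to0,
\end{equation}
both in $\mathfrak P$ and in $\Lambda_G$-modules. For $H=ZK$ or $\tilde I$, a resolution of $L$ by finite free $\Lambda_H$-modules computes both the continuous and the abstract $\Ext$ groups. By Shapiro's lemma and the five lemma, $\Ext^i_{\mathfrak P}(L,L')=\Ext^i_{\Lambda_G}(L,L')$. Inverting $p$ finishes the proof.
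\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
After a common twist, $D$ and $D'$ are \'etale. Write $D=D_{\rig}(\rho)$. By \cite[\S\S1, 6]{PT} (and \cite{Pas} for $p\geq5$), the successive extensions of $\Pi(\rho)$ form a direct factor of $\Ban^{\fl}_\zeta$, and Colmez's functor identifies this factor with the $R_D$-modules of finite length. We have composed the anti-equivalence given there with $E$-linear duality. Now apply Theorem \ref{thmA}, whose case $i=1$ gives essential surjectivity. The last formula in (1) is the computation of $\Ext^\bullet_{R_D}(E,E)$ by the Koszul complex.
\end{proof}

We turn to Theorem \ref{thmC}. Write $\cC=\cC(\Delta,k)$ and $\pi_0=\pi(\Delta)$, which is irreducible. By \cite[Thm.~0.6]{Col19} there is a representation $\Omega$, denoted $\pi(\Delta,k)$ in \cite{Din1}, with exact sequences
\begin{equation}\label{seqO}
0\to\pi_{\alg}^{\oplus2}\to\Omega\to\pi_c\to0,\qquad\qquad0\to\pi_{\alg}\to\Omega\to\pi(D_x)\to0.
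\end{equation}

Let $\fc=(\mathfrak h-1)^2+4u^+u^-$, where $\mathfrak h,u^+,u^-$ is the standard basis of $\fsl_2$. This element is central in $D(G,E)$. It acts on $\Sym^{j-1}E^2$ by $j^2$, and on $\pi(D)$ by the square of the difference of the Sen weights \cite{Dos}. Put $V=\Sym^kE^2$. If $\fc$ acts on $\pi$ by an operator $c'$, then by Kostant's theorem (see \cite[\S2]{BG}) its action on $\pi\otimes V$ satisfies
\begin{equation}\label{kostant}
\prod_{j=0}^k\big(\fc-(\sqrt{c'}+k-2j)^2\big)=0.
\end{equation}
The left side is a polynomial in $\fc$ and $c'$.

If $\fc$ is nilpotent on $\pi$, let $T_+\pi$ be the generalized $k^2$-eigenspace of $\fc$ on $\pi\otimes V$. If $\fc-k^2$ is nilpotent on $\pi'$, let $T_-\pi'$ be the generalized $0$-eigenspace on $\pi'\otimes V^\vee$. Tensoring with $V$ and with $V^\vee$ are exact biadjoint functors on all $D(G,E)$-modules, and they preserve coadmissibility \cite{JLS}. There are no $\Ext$ groups between different generalized eigenvalues of $\fc$. Hence
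\begin{equation}\label{adj}
\Ext^i_G(T_+\pi,\pi')=\Ext^i_G(\pi,T_-\pi'),\qquad\Ext^i_G(\pi',T_+\pi)=\Ext^i_G(T_-\pi',\pi).
\end{equation}
In our normalization, \cite[Thm.~1.1 (2)]{Din2} is an exact sequence
\begin{equation}\label{seqT}
0\to\pi_c\to T_+\pi_0\to\Omega\to0.
\end{equation}

\begin{lemma}\label{transl}
Suppose $\fc$ is nilpotent on $\pi$. The maps $\pi\to T_-T_+\pi$ adjoint to $1,\fc\in\End(T_+\pi)$ give an isomorphism $\pi^{\oplus2}\cong T_-T_+\pi$. Moreover $T_-\pi_{\alg}=0$ and $T_-\pi_c\cong\pi_0$.
\end{lemma}
\begin{proof}
The maps are $G$-equivariant, and bijectivity is a statement about $\fsl_2$-modules. By exactness we may assume $\fc\pi=0$. We then have a morphism of projective functors, so by \cite[Thm.~3.5]{BG} it suffices to treat the Verma module $\mathsf M$ of highest weight $-1$. Its block in category $\cO$ is semisimple, and $T_+\mathsf M$ is the big projective module, with endomorphism ring $E[\fc]/(\fc-k^2)^2$. This proves the first assertion. We have $T_-\pi_{\alg}=0$ because $\fc$ is invertible on finite dimensional modules. By \eqref{seqO} and \eqref{seqT}, $\pi_0^{\oplus2}$ is then an extension of $T_-\pi_c$ by itself.
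\end{proof}

\begin{lemma}\label{bounds}
(1) $\Ext^i_G(\pi_{\alg},\pi)=0$ for all $\pi$ and $i>3$. Also $\Ext^i_G(\pi_{\alg},\pi_{\alg})=0$ for $i=1,2$.

(2) There is $i_0$ such that $\Ext^i_G$ vanishes on $\cC\times\cC$ for $i>i_0$.

(3) $\dim\Ext^1_G(\pi(D_x),\pi_c)\leq2$ for $x\in C(E)$.
\end{lemma}
\begin{proof}
(1) Work with the central character of $\pi_\infty$. The Chevalley--Eilenberg complex $\cD_G\otimes\wedge^\bullet\fsl_2$ resolves the algebra $\cD_G^\infty$ of smooth distributions \cite[Prop.~3.1]{ST05}. The supercuspidal $\pi_\infty$ is a direct summand of the compact induction of a character of $ZH$, for a small compact open subgroup $H$. So it is a projective right $\cD_G^\infty$-module, and $\pi_\infty^\vee$ is an injective left module. With $W=\Sym^{k-1}E^2$, this gives
\[
\Ext^i_G(\pi_{\alg},\pi)=\Hom_{\cD_G^\infty}\big(H_i(\fsl_2,\pi^\vee\otimes W),\pi_\infty^\vee\big).
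\]
Both claims follow, the second by Whitehead's lemmas.

(2) Let $H\subset I\cap\SL_2(\Z_p)$ be uniform and open, so that $\cD_{ZH}=D(H,E)$. The module $\pi(D_x)^\vee$ is finitely generated and of finite projective dimension over this ring, by flat base change from $\cO_E[[H]]$. So its quotient $\pi_{\alg}^\vee$ is finitely generated, and so is the summand $\pi_\infty^\vee$ of $\pi_{\alg}^\vee\otimes W$. Thus $\pi_\infty|_H$ is a subrepresentation, hence a summand, of some $C^\infty(H,E)^n$. By the Chevalley--Eilenberg resolution, $\pi_\infty^\vee$ and $\pi_{\alg}^\vee$ have finite projective dimension. So has $\pi_c^\vee$, by \eqref{seqD}. Corestriction gives the same over $\cD_{ZK}$ and $\cD_{\tilde I}$. The analogue of \eqref{MV} gives it over $\cD_G$.

(3) Put $e^i=\Ext^i_G(-,\pi_{\alg})$. By \eqref{adj}, $e^\bullet(T_+\pi_0)=0$. So \eqref{seqT} gives $e^{i+1}(\Omega)\cong e^i(\pi_c)$, and in particular $e^0(\Omega)=e^1(\Omega)=0$. The first sequence in \eqref{seqO} and (1) now give $e^1(\pi_c)\cong E^2$ and $e^2(\pi_c)\cong e^2(\Omega)\cong E^2$. By \eqref{seqD} and (1), $\dim e^2(\pi(D_x))\leq2$. Choose $x'\neq x$. Then $D_{x'}\not\cong D_x$, so $\Ext_G^\bullet(\pi(D_x),\pi(D_{x'}))=0$ by Theorem \ref{thmB}. The sequence \eqref{seqD} for $x'$ gives $\Ext^1_G(\pi(D_x),\pi_c)\cong e^2(\pi(D_x))$.
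\end{proof}

For $D$ satisfying $(*)$, restriction to $\Z_p$ as in (b) gives a map $\iota:\pi(D_M)^\vee\to\check D_M$ to the Cartier dual, natural in $M$. It is continuous, $\cR_E^+$-linear and $(\psi,\Gamma)$-equivariant. Here $\cR_E^+=D(\Z_p,E)$, $\psi$ and $\Gamma$ act on the source through the mirabolic subgroup $\mat**01$. We write $\Hom_{(\psi,\Gamma)}$ for the space of such maps, following \cite{BD2}. We use two known facts.
\begin{itemize}
\item The map $\iota$ is injective on $\pi(D_x)^\vee$ \cite[Prop.~2.20]{Col19}.
\item The image of $\pi_0^\vee$ generates $\check\Delta$ over $\cR_E$, and $\iota$ induces $\Hom_{(\varphi,\Gamma)}(\check\Delta,D')\cong\Hom_{(\psi,\Gamma)}(\pi_0^\vee,D')$ for every $(\varphi,\Gamma)$-module $D'$ \cite[Thm.~2.1 and its proof]{Din1}.
\end{itemize}
By d\'evissage, the image of $\pi(\Delta_M)^\vee$ generates $\check\Delta_M$.

\begin{lemma}\label{coord}
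In any basis of $N$ we have $\nu=\mat abd{-a}$ with $R=E[[a,b,d]]$. The element $\fc$ acts on each $\pi(\Delta_M)$ by $c=\nu^2$.
\end{lemma}
\begin{proof}
Since $\Delta$ is de Rham, $a,b,d\in\fm$. As $R$ is regular of dimension three, it suffices to show that a first order deformation with $\nu=0$ is trivial. An unramified twist of $\Delta$ is $D_{\rig}(\rho)$. By Sen's theorem, a deformation of $\rho$ with zero Sen operator has finite inertia image. So its class in $H^1(\ad^0\rho)$ is unramified. The space of unramified classes has the same dimension as $H^0(\ad^0\rho)=0$.

For the second claim we follow \cite{Dos}. Let $B=R/\fm^n$. By Theorem \ref{thmB}, $\fc$ acts on $\pi(\Delta_B)$ by some $c'\in B$. The central character of $\pi(\Delta_B)^\vee$ has weight $1$, so $\iota$ carries $\mathfrak h$ to $2\nabla-1$. It carries $u^+$ to $t$. Hence $4(\nabla-1)^2-c'$ maps the image of $\iota$ into $t\check\Delta_B$. Modulo $t$ this operator is $\cR_E$-linear, so it vanishes on $\check\Delta_B/t$. Passing to the Cartier dual gives $\nu^2=c'$.
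\end{proof}

The next lemma is close to results of Wu \cite{Wu}. We give a direct proof.

\begin{lemma}\label{link}
For $y\in Y(B)$ there is a $B$-linear isomorphism $T_-\pi(D_y)\cong\pi(\Delta_B)$, where $\Delta_B$ is defined by the image of $y$ in $\Spec R$.
\end{lemma}
\begin{proof}
We first show that every $\mu\in\Hom_{(\psi,\Gamma)}(\pi(\Delta_M)^\vee,D')$ equals $g\circ\iota$ for a unique morphism $g:\check\Delta_M\to D'$. Uniqueness is clear. For existence, write $0\to E\to M\to M'\to0$. By induction, $\mu$ restricts on $\pi(\Delta_{M'})^\vee$ to some $g'\circ\iota$. Let $D''$ be the quotient of $\check\Delta_M\oplus D'$ by the graph of $g'$. It is an extension of $\check\Delta$ by $D'$. The pair $(\iota,\mu)$ induces a map $\pi_0^\vee\to D''$, which by Ding's theorem factors through a section $\check\Delta\to D''$. The preimage of this section in $\check\Delta_M\oplus D'$ is the graph of the required $g$.

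By Lemma \ref{transl}, $T_-\pi(D_y)$ is a flat deformation of $\pi_0$ over $B$. By Theorem \ref{thmB} it is $\pi(\Delta')$, for a deformation $\Delta'$ of $\Delta$ over $B$. So $\pi(\Delta')^\vee$ is a summand of $\pi(D_y)^\vee\otimes V$. Let $\ell$ be a non-zero linear form on $V$ invariant under the mirabolic subgroup. The composite
\[
\pi(\Delta')^\vee\xrightarrow{1\otimes\ell}\pi(D_y)^\vee\xrightarrow{\ \iota\ }\check D_y
\]
comes from a morphism $g:\check\Delta'\to\check D_y$, which is $B$-linear by uniqueness. The $G$-translates of $\ell$ span $V^\vee$, so $1\otimes\ell$ does not kill the $G$-stable subspace $\pi_0^\vee\subset\pi(D_x)^\vee\otimes V$. As $\iota$ is injective on $\pi(D_x)^\vee$, the map $g$ is non-zero on $\check\Delta$.

Dually, we have a $B$-linear map $D_y\to\Delta'$ whose reduction $D_x\to\Delta$ is non-zero. Since $D_x$ is irreducible, this reduction is an isomorphism after inverting $t$. Hence $\Delta_B[1/t]=D_y[1/t]\cong\Delta'[1/t]$. Both $\Delta_B$ and $\Delta'$ have all Sen weights $0$, so neither has a non-zero map to the other's quotient $t^{-n}(\cdot)/(\cdot)$, whose graded pieces have weights $-n,\dots,-1$. Thus $\Delta_B\cong\Delta'$.
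\end{proof}

By Lemma \ref{coord}, $S=E[[a,b,d,h]]/(h^2-a^2-bd)$. Let $\fn$ be its maximal ideal and $N^*=\Hom_S(N,S)$. We recall standard facts about this singularity; see \cite{Yos} for (i) and \cite{VdB} for (iii).
\begin{itemize}
\item[(i)] We can identify $S$ with $E[[a_ib_j]]\subset E[[a_1,a_2,b_1,b_2]]$, so that $N\cong Sa_1+Sa_2$ and $N^*\cong Sb_1+Sb_2$. Thus $\End_S(N)=S$, and multiplication gives $N/\fn N\otimes N^*/\fn N^*\cong\fn/\fn^2$. The modules $N$ and $N^*$ are the only non-free maximal Cohen--Macaulay $S$-modules of rank one. They are exchanged by $h\mapsto-h$.
\item[(ii)] We have $Y=\operatorname{Proj}\Sym_SN$, and the canonical bundle of $Y$ is trivial. The complex $R\Gamma(Y,\cO(j))$ is $N^*,S,N$ for $j=-1,0,1$. The curve $C$ is cut out by a regular section of $\cO(-1)^{\oplus2}$. Splicing its Koszul complex with the Euler sequence gives an exact sequence
\begin{equation}\label{koszul}
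0\to\cO(-1)\to\cO^{\oplus2}\to\cO^{\oplus2}\to\cO(-1)\to\cO_C(-1)\to0.
\end{equation}
\item[(iii)] The functor $\mathcal F\mapsto R\Gamma(Y,\mathcal F(1)\oplus\mathcal F)$ is an equivalence from $D^b(\operatorname{Coh}Y)$ to the bounded derived category of finitely generated $A$-modules. It identifies $D^b_C(Y)$ with the bounded derived category of $A$-modules of finite length.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmC}]
We work in the category of pro-objects of $\cC$, where simple objects have projective envelopes. For a pro-object $P=\varprojlim\pi_n$ put $\Ext^i_G(P,\pi)=\varinjlim\Ext^i_G(\pi_n,\pi)$. This is a $\delta$-functor in $P$, and for $i\leq1$ it gives the $\Ext$ groups of the pro-category. Call $P$ \emph{acyclic} if these groups vanish for all $i>0$ and $\pi\in\cC$. Acyclic objects are projective. Let $P_1$ be the projective envelope of $\pi_{\alg}$. We construct the envelope $P_2$ of $\pi_c$, show that $\End(P_1\oplus P_2)^{\mathrm{op}}$ surjects onto $A$, and then show that this surjection is bijective.

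\smallskip
\noindent(1) \emph{The envelope of $\pi_c$.} Let $P_0=\varprojlim\pi(\Delta_{R/\fm^n})$. By Theorem \ref{thmB}, $\End(P_0)=R$, and $\Ext^\bullet_G(P_0,\pi_0)$ is $E$ in degree $0$. Put $P_2=T_+P_0$. By \eqref{adj} and Lemma \ref{transl}, $\Ext^\bullet_G(P_2,\pi_{\alg})=0$, and $\Ext^\bullet_G(P_2,\pi_c)$ is $E$ in degree $0$. So $P_2$ is acyclic and is the projective envelope of $\pi_c$.

Lemma \ref{transl} gives $\End(P_2)=\Hom(P_0,T_-T_+P_0)=R\oplus R\fc$. By Lemma \ref{coord}, \eqref{kostant} holds on $P_2$ with $c'=c$. The factors with $0<j<k$ have an invertible product there. So $(\fc-k^2-c)^2=4k^2c$, and $h=\pm(\fc-k^2-c)/2k$ identifies $\End(P_2)$ with $S$.

Consider the $S$-module $N_1=\Hom(P_1,P_2)$. The functor $M\mapsto\Hom(P_1,T_+\pi(\Delta_M))$ is exact, and it takes $E$ to $E^2$ by \eqref{seqO} and \eqref{seqT}. So $N_1$ is free of rank two over $R$. Hence it is maximal Cohen--Macaulay of rank one over $S$. The quotient $\Omega$ of $P_2$ contains $\pi_c$ only once, so it is a quotient of $P_2/\fn P_2$. It contains $\pi_{\alg}$ twice, so $\dim N_1/\fn N_1\geq2$ and $N_1$ is not free. By (i), we can choose the sign of $h$ so that $N_1\cong N$.

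\smallskip
\noindent(2) \emph{A surjection onto $A$.} Put $A'=\End(P_1\oplus P_2)^{\mathrm{op}}$. The functor $\Hom(P_1\oplus P_2,-)$ identifies pro-objects of $\cC$ with pseudocompact $A'$-modules. It takes $P_2$ to $N\oplus S$, on which $A'$ acts $S$-linearly. This defines a homomorphism $\sigma:A'\to A$.

The map $\sigma$ is bijective on the components $\End(P_2)=S$ and $\Hom(P_1,P_2)=N$. Let $N'\subset N^*$ be the image of $\Hom(P_2,P_1)$. It is an $S$-submodule. Let $e$ be the dimension of its image in $N^*/\fn N^*$. We claim that $e=2$.

Since \eqref{seqD} is non-split, there is a surjection $P_2\to\pi(D_x)$. Its kernel $P'$ corresponds to $N_x\oplus\fn$, where $N_x\subset N$ has codimension one and contains $\fn N$. We have $\Ext^1_G(\pi(D_x),\pi_c)=\Hom(P',\pi_c)$. This is the space of linear forms on $\fn$ which vanish on $\fn^2+N_xN'$. By (i) it has dimension $4-e$. So $e=2$ by Lemma \ref{bounds} (3).

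By Nakayama's lemma, $N'=N^*$. The image of $\End(P_1)$ in $\End_S(N)=S$ then contains $E$ and $NN^*=\fn$. Hence $\sigma$ is surjective.

\smallskip
\noindent(3) \emph{The envelope of $\pi_{\alg}$.} Apply the functor of (iii) to \eqref{koszul}, and regard the terms as $A'$-modules through $\sigma$. The sheaf $\cO$ gives $P_2$, and $\cO_C(-1)$ gives the simple module $E\oplus0$ of $\pi_{\alg}$. We obtain an exact sequence of pro-objects
\[
0\to\bar P_1\to P_2^{\oplus2}\to P_2^{\oplus2}\to\bar P_1\to\pi_{\alg}\to0,
\]
where $\bar P_1$ corresponds to the summand $\Hom_S(N,N\oplus S)$ of $A$. By (2), $\bar P_1$ is a non-zero quotient of $P_1$.

Suppose that $\bar P_1$ is not acyclic. By Lemma \ref{bounds} (2), there are $\pi\in\cC$ and a largest $i\geq1$ with $\Ext^i_G(\bar P_1,\pi)\neq0$. Let $P''$ be the kernel of $\bar P_1\to\pi_{\alg}$. Since $P_2$ is acyclic, $\Ext^i_G(\bar P_1,\pi)\cong\Ext^{i+2}_G(P'',\pi)$. This group sits between $\Ext^{i+2}_G(\bar P_1,\pi)$ and $\Ext^{i+3}_G(\pi_{\alg},\pi)$ in a long exact sequence. The first vanishes by the choice of $i$, and the second by Lemma \ref{bounds} (1). This is a contradiction.

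So $\bar P_1$ is acyclic, hence projective, and therefore $P_1=\bar P_1$. Thus $\sigma$ is an isomorphism. Every object of $\cC$ now has a resolution by finite sums of the acyclic objects $P_1$ and $P_2$. Hence $\Ext^i_G=\Ext^i_A$ on $\cC$. By the Artin--Rees lemma these are the Yoneda groups of $\cC$. This proves part (1) of the theorem.

\smallskip
\noindent(4) \emph{The dictionary.} Define $\fA$ by composing with the inverse of the equivalence (iii). The simple modules $E\oplus0$ and $0\oplus E$ correspond to $\cO_C(-1)$ and $\cO_C(-2)[1]$. Moreover
\[
R\Gamma(Y,\fA(\pi))=\Hom(P_2,\pi)=\Hom(P_0,T_-\pi),
\]
which gives the assertion on $T_-$.

Let $y\in Y(B)$. By flatness and \eqref{seqD}, both modules $\Hom(P_i,\pi(D_y))$ are free of rank one over $B$. The action of $S$ on the second is given by a homomorphism $S\to B$. By Nakayama's lemma, a generator of the second gives a surjection $N\otimes_SB\to\Hom(P_1,\pi(D_y))$. By (ii), these data define a point $y'\in Y(B)$, functorially in $B$. The $A$-modules attached to $\pi(D_y)$ and to $y'_*\cO_{\Spec B}$ are the same quotient of $(N\oplus S)\otimes_SB$. So it remains to show that $y'=y$.

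By Lemma \ref{link} and the assertion on $T_-$, the points $y$ and $y'$ have the same image in $\Spec R$. Apply this to the Artinian quotients of $\widehat\cO_{Y,x}$, for $x\in C(E)$. The points $y'$ then define a $\nu$-stable direct summand of rank one in $N\otimes_R\widehat\cO_{Y,x}$. It suffices to show that there is only one such summand.

Choose a basis of $N$ whose first vector reduces into $\cL_x$, and write $\nu$ as in Lemma \ref{coord}. The tautological line is spanned by a vector $(1,u)$, with $d=2au+bu^2$ and $\widehat\cO_{Y,x}=E[[a,b,u]]$. Over the fraction field, $\nu$ has the distinct eigenvalues $\pm(a+bu)$, and its other eigenline is spanned by $(b,-2a-bu)$. These coordinates are coprime non-units, so this eigenline does not come from a direct summand. Hence $y'=y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is Serre duality on $Y$ for complexes supported on $C$. By (ii), $\Ext^i_Y(\cO_C,\cO_C(n))$ has a filtration with graded pieces
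\[
H^{i-j}\big(C,\wedge^j(\cO(-1)^{\oplus2})\otimes\cO(n)\big).
\]
The cases $n=0,\pm1$ give the dimensions. Finally,
\[
\Ext^1_G(\pi_c,\pi_{\alg})=\Hom(\cO_C(-2),\cO_C(-1))=H^0(C,\cO(1))=D_{\dR}(\Delta).
\]
The cone of the map given by $v\neq0$ is the skyscraper sheaf at the point $x$ with $\cL_x=Ev$. This sheaf is $\fA(\pi(D_x))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Call two representations \emph{orthogonal} if all $\Ext_G$ groups between them vanish, in both directions. By Theorem \ref{thmB} and twisting, we may assume that one block is $\cC=\cC(\Delta,k)$. Let $\cC'$ be the other, and let $\pi(D')\in\cC'$. We may assume that $\fc$ acts on $\pi(D')$ by $k^2$. Then $D'$ has Sen weights $(0,k)$, so it lies in a $(\varphi,\Gamma)$-module $\Delta'\subset D'[1/t]$ of Sen weights $(0,0)$. We have $\Delta'\not\cong\Delta$, since the blocks are distinct.

We claim that $T_-\cC'\subset\cC(\Delta')$. If $\Delta'$ is de Rham, then $\cC'=\cC(\Delta',k)$ and this is Lemma \ref{transl}. Otherwise $\pi(D')$ is a quotient of $T_+\pi(\Delta')$ by \cite[Thm.~1.1 (1)]{Din2}, and the claim again follows from Lemma \ref{transl}. By \eqref{adj} and Theorem \ref{thmB}, $T_+\pi_0$ is therefore orthogonal to $\cC'$.

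Suppose that $\pi\in\cC'$ is also orthogonal to some $\pi(D_x)$, and put $e^i=\Ext^i_G(-,\pi)$. The sequences \eqref{seqO}, \eqref{seqT} and \eqref{seqD} give, for all $i\in\Z$,
\[
e^{i+2}(\pi_{\alg})\cong e^{i+2}(\Omega)\cong e^{i+1}(\pi_c)\cong e^i(\pi_{\alg}).
\]
These groups vanish in negative degrees, hence in all degrees. The same argument applies to $\Ext^i_G(\pi,-)$. So $\pi$ is orthogonal to $\cC$.

By Theorem \ref{thmB} this applies to $\pi=\pi(D')$, which finishes the proof if $\cC'=\cC(D')$. If $\cC'=\cC(\Delta',k)$, we now know that every object of $\cC$ is orthogonal to $\pi(D')$. We conclude by the same argument with the two blocks exchanged.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BaD} D.~Banerjee and S.~Das. A note on extensions of $p$-adic representations of $\GL_2(\Q_p)$. arXiv:2601.07707.
\bibitem{Ber} L.~Berger. \'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es. \emph{Ast\'erisque} 319, 2008.
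\bibitem{BG} J.~Bernstein and S.~Gelfand. Tensor products of finite and infinite dimensional representations of semisimple Lie algebras. \emph{Compositio Math.} 41, 1980.
\bibitem{Br} C.~Breuil. $\Ext^1$ localement analytique et compatibilit\'e local-global. \emph{Amer. J. Math.} 141, 2019.
\bibitem{BD1} C.~Breuil and Y.~Ding. Higher $\cL$-invariants for $\GL_3(\Q_p)$ and local-global compatibility. \emph{Camb. J. Math.} 8, 2020.
\bibitem{BD2} C.~Breuil and Y.~Ding. Sur un probl\`eme de compatibilit\'e local-global localement analytique. arXiv:1902.03357.
\bibitem{Col10} P.~Colmez. Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules. \emph{Ast\'erisque} 330, 2010.
\bibitem{Col16} P.~Colmez. Repr\'esentations localement analytiques de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules. \emph{Represent. Theory} 20, 2016.
\bibitem{Col19} P.~Colmez. Correspondance de Langlands locale $p$-adique et changement de poids. \emph{J. Eur. Math. Soc.} 21, 2019.
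\bibitem{CD} P.~Colmez and G.~Dospinescu. Compl\'et\'es universels de repr\'esentations de $\GL_2(\Q_p)$. \emph{Algebra Number Theory} 8, 2014; arXiv:1301.7647.
\bibitem{CDP} P.~Colmez, G.~Dospinescu and V.~Pa\v{s}k\=unas. The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$. \emph{Camb. J. Math.} 2, 2014.
\bibitem{Din1} Y.~Ding. Locally analytic $\Ext^1$ for $\GL_2(\Q_p)$ in de Rham non trianguline case. arXiv:2307.03893.
\bibitem{Din2} Y.~Ding. Change of weights for locally analytic representations of $\GL_2(\Q_p)$. arXiv:2307.04332.
\bibitem{Dos} G.~Dospinescu. Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique. \emph{Math. Ann.} 354, 2012.
\bibitem{DLB} G.~Dospinescu and A.-C.~Le Bras. Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique. \emph{Ann. of Math.} 186, 2017.
\bibitem{DEG} A.~Dotto, M.~Emerton and T.~Gee. A categorical $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. arXiv:2603.26887.
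\bibitem{EGH} M.~Emerton, T.~Gee and E.~Hellmann. An introduction to the categorical $p$-adic Langlands program. arXiv:2210.01404.
\bibitem{EP} M.~Emerton and V.~Pa\v{s}k\=unas. On the effaceability of certain $\delta$-functors. \emph{Ast\'erisque} 331, 2010.
\bibitem{JLS} A.~Jena, A.~Lahiri and M.~Strauch. Translation functors for locally analytic representations. arXiv preprint, 2021.
\bibitem{Ked} K.~Kedlaya. Slope filtrations for relative Frobenius. \emph{Ast\'erisque} 319, 2008.
\bibitem{LSW} Z.~Li, B.~Su and Z.~Wu. Bernstein--Zelevinsky duality for equivariant vector bundles on Drinfeld spaces. arXiv:2611.23831.
\bibitem{Pas} V.~Pa\v{s}k\=unas. The image of Colmez's Montreal functor. \emph{Publ. Math. IH\'ES} 118, 2013.
\bibitem{PT} V.~Pa\v{s}k\=unas and S.-N.~Tung. Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$. \emph{Forum Math. Sigma} 9, 2021.
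\bibitem{ST03} P.~Schneider and J.~Teitelbaum. Algebras of $p$-adic distributions and admissible representations. \emph{Invent. Math.} 153, 2003.
\bibitem{ST05} P.~Schneider and J.~Teitelbaum. Duality for admissible locally analytic representations. \emph{Represent. Theory} 9, 2005.
\bibitem{Su} B.~Su. On the locally analytic $\Ext^1$-conjecture in the $\GL_2(L)$ case. arXiv:2504.17683.
\bibitem{VdB} M.~Van den Bergh. Three-dimensional flops and noncommutative rings. \emph{Duke Math. J.} 122, 2004.
\bibitem{Wu} Z.~Wu. Geometric translations of $(\varphi,\Gamma)$-modules for $\GL_2(\Q_p)$. arXiv:2405.16637.
\bibitem{Yos} Y.~Yoshino. \emph{Cohen--Macaulay modules over Cohen--Macaulay rings}. London Math. Soc. Lecture Note Series 146, 1990.
\end{thebibliography}
\end{document}
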